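\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\def\RR{\mathbb{R}}
\def\FF{\mathbb{F}}
\def\CC{\mathcal{C}}
\def\eps{\varepsilon}

\begin{document}

\title{Exponential lower bounds for Borsuk type questions\\ in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the number of parts of smaller diameter needed to partition a finite set in $\RR^d$ can be exponential in $d$. This settles a problem of Kalai. The best earlier lower bounds were of the form $c^{\sqrt d}$, and an exponential upper bound is known.
\smallskip

More generally, for every $r\ge 2$ there is an $\eps>0$ such that, for all large $d$, some finite set of diameter $1$ in $\RR^d$ cannot be colored with $(1+\eps)^d$ colors without creating a monochromatic regular simplex with $r$ vertices and side length $1$. Frankl, Pach, Reiher, and R\"odl had obtained this with $(1+\eps)^{\sqrt d}$ colors. The proof combines codes on modular curves, expander graphs, and the Croot--Lev--Pach lemma.
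\end{abstract}

\section{Introduction}

Let $b(d)$ be the least number such that every bounded set of positive diameter in $\RR^d$ splits into $b(d)$ parts of smaller diameter. Borsuk~\cite{Bor33} asked whether $b(d)=d+1$, and Kahn and Kalai~\cite{KaK93} showed that in fact $b(d)\ge 1.2^{\sqrt d}$ for large $d$. Frankl, Pach, Reiher, and R\"odl~\cite[Theorem 1]{FPRR} strengthened the conclusion: with fewer than $(1+\eps(r))^{\sqrt d}$ parts, one cannot even avoid $r$ points in one part whose mutual distances all equal the diameter. We replace $\sqrt d$ by $d$ in both results.

\medskip
\noindent{\bf Theorem 1.} {\em Let $r\ge 2$. There is an $\eps=\eps(r)>0$ such that, for all sufficiently large $d$, some finite set $P\subset\RR^d$ of diameter $1$ has the following property. Every subset of $P$ with at least $(1+\eps)^{-d}|P|$ elements contains $r$ points at mutual distance $1$. In particular, every coloring of $P$ with at most $(1+\eps)^d$ colors has $r$ such points in one color class.}
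\medskip

Together with Schramm's upper bound~\cite{Sch88}, the case $r=2$ determines the order of magnitude of $\log b(d)$ and answers a question of Kalai~\cite[Problem 2.1]{Ka15}.

\medskip
\noindent{\bf Corollary 2.} {\em There is a constant $c>1$ such that $c^d\le b(d)\le\bigl(\sqrt{3/2}+o(1)\bigr)^d$ for all sufficiently large $d$.}
\medskip

The examples for $r=2$ can be made of $0$--$1$ vectors. Call a family of sets {\em $t$-intersecting} if any two members share at least $t$ elements. The next result shows that Larman's combinatorial version of Borsuk's conjecture (see~\cite{Ka15}) fails by an exponential factor.

\medskip
\noindent{\bf Theorem 3.} {\em There is a constant $c>1$ such that, for all sufficiently large $d$ and a suitable $t$, some $t$-intersecting family of equal-sized subsets of $\{1,\dots,d\}$ is not a union of fewer than $c^d$ families that are $(t+1)$-intersecting.}
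\medskip

Our constants are extremely close to $1$, and we do not determine the best ones. The dependence of $\eps$ on $r$ in Theorem 1 is unavoidable, by the following routine observation.

\medskip
\noindent{\bf Proposition 4.} {\em For fixed $r\ge2$, every set of diameter $1$ in $\RR^d$ has a coloring with $\bigl(\frac r{r-1}+o(1)\bigr)^{d/2}$ colors in which no color class contains $r$ points at mutual distance $1$.}
\medskip

Section 2 reviews earlier work and the origin of our tools. Sections 3 and 4 prepare these tools. The set $P$ is constructed in Section 5, and Theorems 1 and 3 are proved in Section 6. Proposition 4 and some open questions are in Section 7.

\section{A short history}

{\bf I. Borsuk's problem.} Kahn and Kalai applied the Frankl--Wilson theorem~\cite{FrW81} to vectors with $n$ coordinates, and then used the map $x\mapsto x\otimes x$ to turn orthogonal pairs into diameters. This squares the dimension, which explains the exponent $\sqrt d$. Raigorodskii~\cite{Ra99} raised the base from $1.2$ to $1.2255\ldots$. The best bound known to us is the recent one of Akhiiarov, Koshelev, Kupavskii, and Raigorodskii~\cite{AKKR}: $b(d)\ge(1.37+o(1))^{\sqrt d}$, with base $1.3839$ along a subsequence. The upper bound in Corollary 2 is due to Schramm~\cite{Sch88}; see also Bourgain and Lindenstrauss~\cite{BoL91}. In small dimensions, finite counterexamples are known for $d=64$~\cite{JeB14} and $d=63$~\cite{Ji26}, and an infinite one has been announced for $d=9$~\cite{OAI26}.
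\smallskip

Kalai~\cite{Ka15} proposed to seek an exponential bound among algebraic-geometry codes with many words of maximum weight. Our construction follows this general suggestion.

\medskip
\noindent{\bf II. Diameter hypergraphs.} Following~\cite{FPRR}, let $H_r(P)$ be the hypergraph on $P$ whose edges are the $r$-sets in which all distances equal the diameter of $P$. Let $\chi_r(d)$ be the largest chromatic number of $H_r(P)$ over finite sets $P\subset\RR^d$. The bound $\chi_r(d)\ge(1+\eps(r))^{\sqrt d}$ of~\cite{FPRR} comes from the Kahn--Kalai set and a theorem of Frankl and R\"odl~\cite{FrR87}. Theorem 1 and Proposition 4 give
\[
\log\chi_r(d)=\Theta(d)\qquad\text{for every fixed } r\ge 2.
\]

\medskip
\noindent{\bf III. The method.} The points of our set correspond to the elements of a vector space of tuples of functions on a curve over a finite field. The squared distance of two tuples is roughly the number of places where they differ, with a small deduction whenever their difference fails a local test. A tuple that passes nearly all tests must carry a certificate that it vanishes at a prescribed number of places. This makes the tuples that pass all tests the longest differences.
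\smallskip

The polynomial method applies once we know that no polynomial of small degree separates these tuples from $0$. The obstacle is that the certificate depends on the tuple in a complicated way. We hide it, by multiplying it by a function that is never identically zero but that polynomials of small degree cannot distinguish from zero.
\smallskip

Several ingredients are borrowed. The rank bound is due to Croot, Lev, and Pach~\cite{CLP17}, and we apply it to differences as Green~\cite{Gr17} did. Lemma~\ref{slice} is a Frankl--Wilson type fact, essentially due to Heged\H us~\cite{He10}. Lemma~\ref{parity} adapts the work of Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Scho08} on parity equations. G\"o\"os, Jain, and Watson~\cite{GJW18} used parity equations on expanders to pass a similar square root barrier in extension complexity. Modular curves with many points go back to Ihara~\cite{Ih81} and to Tsfasman, Vl\u adu\c t, and Zink~\cite{TVZ82}. Automorphisms of algebraic-geometry codes were used for proof checking in~\cite{BKKMS16}. Lemma~\ref{gadget} combines a device of Rumely~\cite{Ru80} and Poonen~\cite{Po09} with Cassels' descent~\cite{Ca55}.

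\section{Polynomials and differences}

In this section $\FF$ is a field with $Q$ elements and characteristic $p$.

\begin{dfn}
A subset $S$ of a finite vector space over $\FF$ is {\em $k$-forcing} if every polynomial of degree at most $k$ that vanishes on $S$ also vanishes at $0$.
\end{dfn}

\begin{lemma}\label{clp}
Let $S\subseteq\FF^N\setminus\{0\}$ be $k$-forcing, and put $\delta=2\exp(-k^2/(2NQ^2))$. If $A\subseteq\FF^N$ has density at least $2\delta$, then $A\cap(A-w)$ has density at least $\delta/\binom{N+k}{k}$ for some $w\in S$.
\end{lemma}

\noindent{\bf Proof.} On polynomials of degree at most $k$, evaluation at $0$ is a linear combination of the evaluations at the points of some $S_0\subseteq S$ with $|S_0|\le\binom{N+k}k$. So there is a function $\mu\colon\FF^N\to\FF$, supported on $S_0\cup\{0\}$, such that $\mu(0)=1$ and $\sum_v\mu(v)F(v)=0$ whenever $\deg F\le k$.

Write $\mu$ as a polynomial with all exponents below $Q$. Its degree is less than $(Q-1)N-k$. Otherwise we could multiply $\mu$ by the monomial that completes one of its top monomials to $\prod v_i^{Q-1}$, and the sum of the product over $\FF^N$ would be nonzero.

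Each monomial of $\mu(u-v)$ has degree at most $((Q-1)N-k)/2$ in $u$ or in $v$. Hence the rank of the matrix $(\mu(u-v))_{u,v}$ is at most twice the number of monomials of at most this degree with exponents below $Q$. By Hoeffding's inequality, the rank is at most $\delta Q^N$.

Let $A'$ consist of those $v\in A$ with $v+w\notin A$ for all $w\in S_0$. The submatrix indexed by $A'$ is an identity matrix, so $A'$ has density at most $\delta$. The rest of $A$ is covered by the sets $A\cap(A-w)$ with $w\in S_0$. \hfill$\Box$

\begin{lemma}\label{slice}
Let $q$ be a power of $p$ and let $q\le t\le R-q$. Suppose that a polynomial $F$ of degree less than $q$ vanishes at all points of $\{0,1\}^R$ with exactly $t$ ones. Then it vanishes at all points whose number of ones is congruent to $t$ modulo $q$.
\end{lemma}

\noindent{\bf Proof.} Let $y$ have $t+q$ ones, and select $2q-1$ of them. For a set $Y$ of selected coordinates, obtain $y_Y$ by changing them to $0$. As a function of $Y$, the value $F(y_Y)$ is a linear combination of the indicators of $T\subseteq Y$ with $|T|<q$. The number of $q$-sets $Y\supseteq T$ is $\binom{2q-1-|T|}{q-1}$. By Lucas' theorem, this is $1$ modulo $p$ if $T=\emptyset$ and $0$ otherwise. Hence $F(y)=\sum_{|Y|=q}F(y_Y)=0$. Iterating this step covers all larger numbers of ones, and exchanging $0$ and $1$ covers the smaller ones. \hfill$\Box$

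\section{Expanders and modular curves}

From now on, $\ell$ is a large prime, $\Gamma={\rm PSL}_2(\FF_\ell)$, and $\gamma=|\Gamma|=\ell(\ell^2-1)/2$.

\medskip
\noindent{\bf I. Flows and parity equations.} Put $\lambda=10^{-5}$. By Selberg's theorem, the Cayley graphs of the groups $\Gamma$ with respect to the two elementary matrices form an expander family; see~\cite[Section 4.4]{Lu94}. Take all words of a large fixed length in these matrices, their inverses, and the identity. We get an absolute constant $\Delta\ge10^4$ and elements $\sigma_1,\dots,\sigma_\Delta\in\Gamma$, with repetitions, such that
\begin{equation}\label{mix}
\bigl|e(U)-\Delta|U|^2/\gamma\bigr|\le\lambda\Delta|U|\qquad\text{for all }U\subseteq\Gamma.
\end{equation}
Here an {\em edge} is a pair $(x,\nu)\in\Gamma\times[\Delta]$, its ends are $x$ and $\sigma_\nu x$, and $e(U)$ counts the edges with both ends in $U$.

\begin{lemma}\label{flow}
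If $A,A'\subseteq\Gamma$ have the same size, then there are functions $f_1,\dots,f_\Delta\colon\Gamma\to\{-1,0,1\}$ with
$\sum_\nu\bigl(f_\nu(x)-f_\nu(\sigma_\nu x)\bigr)=1_A(x)-1_{A'}(x)$ for all $x$.
\end{lemma}

\noindent{\bf Proof.} By \eqref{mix}, at least $|U|$ edges leave any set $U$ with $|U|\le\gamma/2$. The max-flow min-cut theorem gives an integral flow with net outflow $1_A-1_{A'}$ in which every edge carries at most one unit. Let $f_\nu(\sigma_\nu x)$ be the flow from $\sigma_\nu x$ to $x$ along the edge $(x,\nu)$. \hfill$\Box$
\medskip

Put $\rho=\lfloor\Delta/100\rfloor$. Choose $\alpha_1,\dots,\alpha_\Delta,\beta_1,\dots,\beta_\Delta\in\FF_2^\rho$ so that any at most $8\lambda\Delta$ of them are linearly independent. This can be done greedily, since $\sum_{i<8\lambda\Delta}\binom{2\Delta}i<2^\rho$. An {\em assignment} is a map $\xi\colon\Gamma\to\FF_2^\rho$. Given constants $\zeta_e\in\FF_2$, we attach to each edge $e=(x,\nu)$ the equation
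\[
\langle\alpha_\nu,\xi(x)\rangle+\langle\beta_\nu,\xi(\sigma_\nu x)\rangle=\zeta_e.
\]
Let $v_e(\xi)$ be $1$ if $\xi$ violates this equation, and $0$ otherwise. The next lemma says that the system is far from solvable, and yet has a solution in a formal sense.

\begin{lemma}\label{parity}
The constants $\zeta_e$ can be chosen so that the following hold.
\begin{enumerate}
\item[(a)] For every assignment and every $U\subseteq\Gamma$ with $|U|\ge\gamma/3$, at least $\gamma/40$ elements $x\in U$ have a violated edge $(x,\nu)$ with $\sigma_\nu x\in U$.
\item[(b)] For every field $\FF$ of odd characteristic there is an $\FF$-valued function $\mu$ on assignments with $\sum_\xi\mu(\xi)=1$ and $\sum_\xi\mu(\xi)v_e(\xi)F(\xi)=0$ for every edge $e$ and every function $F$ that depends on at most $\lambda\gamma/(5\Delta)$ of the values $\xi(x)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Choose the $\zeta_e$ independently and uniformly. If $|U|\ge\gamma/3$, then $e(U)\ge\Delta\gamma/10$. A given assignment violates fewer than a quarter of these edges with probability at most $\exp(-\Delta\gamma/80)$. There are at most $2^{(\rho+1)\gamma}<\exp(\Delta\gamma/80)$ pairs $(\xi,U)$, so some choice satisfies (a).

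Part (b) holds for every choice. For a set $Y$ of edges put $\chi_Y=\prod_{e\in Y}(1-2v_e)$. Up to sign, this is a character of the group of assignments. Suppose $0<|Y|\le\lambda\gamma/2$, and let $U$ be the set of ends of the edges in $Y$. By \eqref{mix} we have $|Y|\le2\lambda\Delta|U|$. So at least half of the vertices $x\in U$ carry at most $8\lambda\Delta$ ends of edges in $Y$. By linear independence, $\chi_Y$ depends on $\xi(x)$ for each such $x$. Thus $\chi_Y$ depends on at least $|U|/2\ge|Y|/(2\Delta)$ values.

Put $R=\lfloor\lambda\gamma/2\rfloor-1$ and $\mu=2^{-\rho\gamma}\sum_{|Y|\le R}\chi_Y$. Only $Y=\emptyset$ contributes to $\sum_\xi\mu(\xi)$, so this sum is $1$. We have $2v_e\chi_Y=\chi_Y-\chi_{Y\triangle\{e\}}$. After cancellation, $\mu v_e$ is therefore a combination of functions $\chi_Y$ with $|Y|\in\{R,R+1\}$. Each of them depends on a value on which $F$ does not depend, and hence $\sum_\xi\chi_Y(\xi)F(\xi)=0$. \hfill$\Box$
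\medskip

We also fix a set $\Sigma\subset\Gamma$ of size $\Delta+2$ that contains $1$ and all $\sigma_\nu$, and satisfies $\Sigma\sigma\ne\Sigma$ for all $\sigma\ne1$. To get one, take a $(\Delta+1)$-set $\Sigma_0$ containing these elements and add an element outside $\Sigma_0\Sigma_0^{-1}\Sigma_0$.

\medskip
\noindent{\bf II. The curves.} The following facts are classical.

\begin{lemma}\label{curve}
Let $p\equiv1\pmod{12}$ be a prime, $\FF=\FF_{p^2}$, and $\ell>p$. There is a Galois extension $K$ of the rational function field $\FF(\jmath)$ with group $\Gamma$, full constant field $\FF$, and genus $g\le\gamma/12$, in which at least $(p-1)/12$ rational places split completely.
\end{lemma}

\noindent{\bf Proof.} Take an elliptic curve over $\FF(\jmath)$ with invariant $\jmath$ and good reduction outside $0,1728,\infty$. Let $K$ be the field cut out by the Galois action on its $\ell$-torsion, modulo scalars. By Igusa's theorem~\cite{Ig59}, the geometric Galois group is $\Gamma$, and the extension is ramified only over $0,1728,\infty$, with indices $3,2,\ell$. Hence $2g-2=\gamma(\frac16-\frac1\ell)$. The determinants of the Galois action are powers of $p^2$, and so are squares. Thus the arithmetic Galois group is also $\Gamma$, and the constant field is $\FF$.

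There are $(p-1)/12$ supersingular invariants. They lie in $\FF$ and differ from $0$ and $1728$; see~\cite[Chapter V]{Si09}. At each of them, the Frobenius endomorphism of the reduced curve over $\FF$ is $\pm p$. This is a scalar, so the place splits completely. \hfill$\Box$
\medskip

Let $X$ be the curve with function field $K$, put $Q=p^2$, and let $m+2\le(p-1)/12$. Choose $m+2$ split places, with fibers $O_0,O_1,\dots,O_m,O_\infty$. Each fiber consists of $\gamma$ rational points and is a free orbit of $\Gamma$. We identify it with $\Gamma$, and also regard it as a divisor. The elements of
\[
\Omega=O_1\cup\dots\cup O_m,\qquad n=|\Omega|=m\gamma,
\]
are called {\em positions}. The {\em star} of a position $x$ is the set $\Sigma x$. Distinct positions have distinct stars.

Put $D=O_\infty$, and write $L(\cdot)$ for Riemann--Roch spaces. For $y\in K$ and $\sigma\in\Gamma$ let $y^\sigma(x)=y(\sigma x)$. The spaces $L(cD)$ are invariant under $\Gamma$, and a nonzero element of $L(cD)$ vanishes at no more than $c\gamma$ positions. For $0\le i\le m$, choose $T_i\in\FF(\jmath)$ with divisor $O_i-D$.

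We will often use the following consequence of the Riemann--Roch theorem. If $Y$ is a set of rational points outside the support of a divisor $E$ and $\deg E-|Y|>2g-2$, then evaluation maps $L(E)$ onto $\FF^Y$. In particular, we can fix linear interpolation maps $\Lambda_i\colon\FF^{O_i}\to L(2D)$.

\medskip
\noindent{\bf III. Vanishing as an equation.} Fix a non-square $\omega\in\FF$. For $i\in[m]$ put $W=T_i/T_0$, a function with divisor $O_i-O_0$. Given $\Phi\in K$, consider the equation
\begin{equation}\label{quad}
\Phi^4/W^2+\omega=\omega y_1^2+W(y_2^2-\omega y_3^2).
\end{equation}

\begin{lemma}\label{gadget}
{\rm(a)} If \eqref{quad} has a solution in $K$, then $\Phi$ is regular and zero at every point of $O_i$.

{\rm(b)} If $\Phi\in L(cD)$ vanishes on $O_i$, then \eqref{quad} has a solution in which each $y_k$ is a quotient of two elements of $L((6c+7)D)$, with a denominator that has no zero on $O_i$.
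\end{lemma}

\noindent{\bf Proof.} Let $x\in O_i$. Over the completion $K_x$, the form $y^2-\omega y'^2$ is anisotropic and its nonzero values have even order, whereas $W$ has order $1$. If $\Phi$ has order at most $0$ at $x$, then the left side of \eqref{quad} is a nonzero square $y_0^2$ in $K_x$. This gives $y_0^2-\omega y_1^2=W(y_2^2-\omega y_3^2)$, which is impossible. So (a) holds. In the same way, the ternary form on the right of \eqref{quad} is anisotropic, and if its value is a unit at $x$, then $y_1,y_2,y_3$ are regular at $x$.

For (b), let $z$ be the left side of \eqref{quad}, and consider
\[
\mathfrak q=-zy_0^2+\omega y_1^2+W(y_2^2-\omega y_3^2).
\]
On $O_i\cup O_0$ the function $z$ takes the value $\omega$, so $z/\omega$ is a local square. At every other place, the ternary part has unit coefficients and is isotropic. By the Hasse--Minkowski theorem for global fields of odd characteristic~\cite[66:1]{OM63}, $\mathfrak q$ is isotropic over $K$. It has no totally isotropic plane, because its ternary part is anisotropic.

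It remains to find a small zero. Let $E$ be the sum of the pole divisors of $z$ and $W$, so that $\deg E\le(4c+3)\gamma$. Lines in $K^4$ correspond to line subbundles of $\mathcal O_X^4$. Take an isotropic one, $\mathcal A$, whose degree $-H\le0$ is as large as possible. The quotient $\mathcal O_X^4/\mathcal A$ has rank $3$ and degree $H$. By Riemann--Roch, it receives a nonzero map from a line bundle $\mathcal B$ of degree $\lfloor H/3\rfloor-g$.

Let $a$ be a local section of $\mathcal A$, and let $b\in\mathcal O_X^4$ lift the image of a local section of $\mathcal B$. Put
\[
a^*=\mathfrak q(b)\,a-\bigl(\mathfrak q(a+b)-\mathfrak q(b)\bigr)\,b.
\]
This vector is isotropic and does not depend on the lift. It is linear in $a$ and quadratic in $b$. It is nonzero if $a$ and $b$ are independent, as they do not span a totally isotropic plane. We obtain a nonzero map $\mathcal A\otimes\mathcal B^{2}\to\mathcal O_X(E)^4$, and hence an isotropic subbundle of degree at least $-H+2\deg\mathcal B-\deg E$. By the choice of $\mathcal A$, we have $2\deg\mathcal B\le\deg E$. Thus $H\le(6c+5)\gamma$.

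Normalize the line $\mathcal A$ by $y_0=1$. This gives a solution of \eqref{quad} in which the pole divisor $E_k$ of $y_k$ has degree at most $H$. By the first paragraph, $E_k$ avoids $O_i$. As denominator take an element of $L((6c+7)D-E_k)$ that equals $1$ on $O_i$. \hfill$\Box$

\section{The point set}

Fix $h\ge1$ with $2^h\ge r$. The constants of the construction are chosen in the order
\[
c_1,\quad c_2,\quad m,\quad p,\quad \tau,\quad \kappa,
\]
each depending only on $h$ and the preceding ones. Then $\ell$ is taken large. The integers $c_1$ and $c_2$ are specified below, and it is essential that they do not depend on $m$. We put $m=c_1+c_2+h+2$, and take a prime $p\equiv1\pmod{12}$ with $p>12(m+2)+2^\rho+2\Delta+1$. The positive numbers $\tau$ and $\kappa$ are sufficiently small.

Let $q$ be the power of $p$ with $\kappa\gamma/p<q\le\kappa\gamma$. Put $t_0=\gamma$, and choose integers $t_1,\dots,t_h$ with
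\begin{equation}\label{targets}
t_j\equiv\gamma\pmod q,\qquad|t_j-\tau^j\gamma|\le q.
\end{equation}
Let $\theta_{i,j}$ be the image under $\Lambda_i$ of the indicator of a fixed $t_j$-element subset of $O_i$. Choose divisors $0\le D_1\le D_2\le D$ of degrees $\lfloor\gamma/9\rfloor$ and $\lfloor\gamma/3\rfloor$. Finally, fix a surjection $\pi\colon\FF\to\FF_2^\rho$ and a right inverse $\iota$ of $\pi$.

\medskip
\noindent{\bf I. Words.} We first set up a formal system of equations in symbols $G_j$ and $s_{j,i}$, for $j\in[h]$ and $i\in[m]$, and in further {\em unknowns}. To the pair $(j,i)$ belong the following {\em tests}.
\begin{enumerate}
\item[(T1)] With one new unknown $u$, the expressions
\[
T_i\,s_{j,i'}\ \ (i'\in[m]),\qquad s_{j,i}^2-s_{j,i},\qquad T_i\,u,\qquad G_j^2u+s_{j,i}-1.
\]
\item[(T2)] For each $J\subseteq[h]$ with $\max J=j$, and with new unknowns $f_1,\dots,f_\Delta$, the expressions
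\[
f_\nu^3-f_\nu\ \ (\nu\in[\Delta]),\qquad
\sum_\nu(f_\nu-f_\nu^{\sigma_\nu})+\theta_{i,|J|}-\prod_{j'\in J}\prod_{\sigma\in\Sigma}s_{j',i}^\sigma.
\]
\end{enumerate}
For each of these tests $\Phi$ we add three new unknowns and the equation \eqref{quad} for the orbit $O_i$. All unknowns just introduced are said to belong to $(j,i)$.

If $G_j$, the $s_{j',i'}$, $u$, and the $f_\nu$ lie in $L(2D)$, then every test lies in $L(cD)$, where $c=2h|\Sigma|$. We put $c_1=6c+13$.

A {\em word of level $j$} is a tuple of functions in $L(c_1D)$. Its {\em primary components} are $G_j$, functions $\Xi_{j,1},\dots,\Xi_{j,m}$, and two functions $y^+,y^-$ for each unknown $y$ belonging to one of the pairs $(j,i)$. For each primary component $V$ it has {\em secondary components} $V^{[1]},\dots,V^{[m]}$. We require only that
\begin{equation}\label{hard}
G_j\in L(2D_2),\qquad\text{and each $V^{[i]}$ vanishes on $O_i$.}
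\end{equation}
The words of level $j$ form a vector space $\CC_j$. The elements $w=(w_1,\dots,w_h)$ of $\CC=\CC_1\oplus\dots\oplus\CC_h$ are called {\em words}. The dimension $N$ of $\CC$ satisfies $\gamma/2\le N=O(\gamma)$.

There are two kinds of {\em relations} that a word may or may not satisfy. The first are
\begin{equation}\label{rankone}
G_j\,V^{[i]}=V\,G_j^{[i]}\qquad(V\text{ primary of level }j,\ i\in[m]).
\end{equation}
The second are the equations \eqref{quad} attached to the tests, after we substitute
\[
s_{j,i}=G_j^{[i]}/G_j,\qquad y=y^+/y^-,\qquad W=T_i/T_0
\]
and multiply by a suitable product of denominators and their translates. The {\em support} of a relation is $J$ if it comes from (T2), and $\{j\}$ otherwise.

Each relation states that a polynomial in the components, their translates by $\Sigma$, and $T_0,T_i,\theta_{i,|J|}$ is zero. The degree of this polynomial is bounded in terms of $h$ alone. So there is a $c_2=c_2(h)$ such that its value always lies in $L(c_2D)$. Consequently, {\em a relation that holds at more than $c_2\gamma$ positions holds identically.} Replacing some $w_j$ by $-w_j$ changes each of these polynomials at most by a sign.

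\medskip
\noindent{\bf II. Bad positions.} The {\em block} of a word $w$ at a position $x$ is the list of the values of all its components on the star $\Sigma x$. It depends linearly on $w$ and lies in a space $\FF^M$, where $M$ depends only on $h$ and $m$. The {\em pattern} $I(x)$ is the set of levels $j$ for which the block of $w_j$ at $x$ is nonzero. A position $x\in O_i$ is {\em bad} for $w$ in each of the following cases.
\begin{enumerate}
\item[(B1)] For some $j\in I(x)$, the function $G_j$ vanishes on all of $\Sigma x$.
\item[(B2)] Some relation whose support is contained in $I(x)$ fails at $x$.
\item[(B3)] For some $j$ and $\nu$, the function $G_j$ is nonzero at $x$ and $\sigma_\nu x$, the values of $\pi(\Xi_{j,i}/G_j)$ at these two points violate the equation of the edge $(x,\nu)$, and $y^-(x)=0$ for some unknown $y$ belonging to $(j,i)$.
\end{enumerate}
Whether $x$ is bad depends only on $x$ and the block, and does not change if the block is negated. A zero block is never bad.

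Call $w$ {\em balanced} if the following holds for every $i$ and every nonempty set $J$ of levels at which $w$ is nonzero: exactly $t_{|J|}$ positions $x\in O_i$ satisfy $I(x)\cap J=\emptyset$.

\begin{lemma}\label{sound}
A word with fewer than $\gamma/40$ bad positions is balanced.
\end{lemma}

\noindent{\bf Proof.} Let $I=\{j:w_j\ne0\}$ and $j\in I$. Some component of $w_j$ is nonzero at $(m-c_1)\gamma$ or more positions. They do not all satisfy (B1), so $G_j\neq0$. By \eqref{hard}, $G_j$ has at most $2\gamma/3$ zeros in $\Omega$. Hence more than $c_2\gamma$ positions have pattern $I$ and are not bad. Therefore all relations with support in $I$ hold identically.

Fix $j\in I$ and $i\in[m]$. Let $U$ be the set of points of $O_i$ where $G_j\ne0$, so that $|U|\ge\gamma/3$. Apply Lemma~\ref{parity}(a) to an assignment that agrees with $\pi(\Xi_{j,i}/G_j)$ on $U$. One of the resulting $\gamma/40$ positions is not bad. By (B3), all denominators $y^-$ belonging to $(j,i)$ are nonzero there, so they are nonzero elements of $K$.

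Thus the $s_{j,i}$ and all unknowns of the levels in $I$ are well defined elements of $K$. They solve the equations \eqref{quad} with support in $I$. By Lemma~\ref{gadget}(a), the corresponding tests vanish on their orbits.

Let $j\in I$ and $x\in O_i$. By (T1), the functions $u$ and $s_{j,i'}$ are regular at $x$, and $s_{j,i}(x)\in\{0,1\}$. If $s_{j,i}(x)=0$, then the last test in (T1) gives $G_j(x)\ne0$. Suppose $s_{j,i}(x)=1$. By \eqref{rankone} we have $V^{[i']}=Vs_{j,i'}$ for all primary $V$ and all $i'$. Taking $i'=i$ and using \eqref{hard}, we get $V(x)=0$. Then $V^{[i']}(x)=0$ for every $i'$ as well. So $s_{j,i}(x)=1$ exactly when all components of $w_j$ vanish at $x$.

It follows that, for nonempty $J\subseteq I$, the double product in (T2) is the indicator of $I(x)\cap J=\emptyset$ on $O_i$. The $f_\nu$ take values in $\{-1,0,1\}$ there. Since $p>2\Delta+1$, the vanishing of the last test in (T2) is an equation between integers. When we sum it over $O_i$, the terms $f_\nu$ cancel and leave the required count. \hfill$\Box$

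\medskip
\noindent{\bf III. Distances.} Let $w$ be balanced, and nonzero exactly at the levels in $I$. By inclusion and exclusion, the number of positions with pattern $I'\subseteq I$ is
\[
n(I,I')=m\sum_{I\setminus I'\subseteq J\subseteq I}(-1)^{|J\cap I'|}\,t_{|J|}.
\]
Use this formula as the definition of $n(I,I')$. For fixed $I$, these numbers add up to $n$. By \eqref{targets}, $n(I,I')$ differs from $(1-\tau)^{|I'|}\tau^{|I\setminus I'|}n$ by at most $2^h\kappa n$. So it is positive, and $n(I,I)\ge(1-2h\tau)n$.

Put $\varphi(\emptyset)=0$, and define $\varphi(I)$ for $I\ne\emptyset$ recursively by
\begin{equation}\label{weights}
\sum_{I'\subseteq I}n(I,I')\,\varphi(I')=n.
\end{equation}
Since $n(I,I)(\varphi(I)-1)=\sum_{I'\subsetneq I}n(I,I')(1-\varphi(I'))$, induction gives $|\varphi(I)-1|\le4h\tau$ for $I\neq\emptyset$.

Let $B=Q^M$ and $\eta=1/(2B)$. We may assume $4h\tau\le\eta/(40m)$. The {\em cost} of the block at $x$ is $(1-\eta)\varphi(I(x))$ if $x$ is bad, and $\varphi(I(x))$ otherwise. Let $\psi(w)$ be the total cost of the $n$ blocks of $w$.

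\begin{lemma}\label{embed}
There is an injection $\mathbf e\colon\CC\to\RR^{Bn}$ with $\|\mathbf e(v)-\mathbf e(w)\|^2=\psi(v-w)$. We have $\psi(w)\le n$ for all $w$, with equality if $w$ is nonzero and has no bad position.
\end{lemma}

\noindent{\bf Proof.} Fix $x$, and let $\psi_x(z)$ be the cost of a block $z\in\FF^M$ at $x$. This function is even, vanishes at $0$, and is within $1/B$ of $1$ elsewhere. If real numbers $a_z$ have sum $0$, then
\[
\sum_{z,z'}a_za_{z'}\psi_x(z-z')\le-\sum_za_z^2+\frac1B\Bigl(\sum_z|a_z|\Bigr)^2\le0.
\]
By Schoenberg's criterion~\cite{Sc35}, the numbers $\psi_x(z-z')$ are the squared distances of $B$ points in $\RR^B$. Apply these embeddings to the $n$ blocks of a word and concatenate the results. The map is injective because a nonzero word has a nonzero block.

If $w$ has at least $\gamma/40$ bad positions, then $\psi(w)\le(1+4h\tau)(n-\eta\gamma/40)\le n$. Otherwise $w$ is balanced by Lemma~\ref{sound}, and the remaining assertions follow from \eqref{weights}. \hfill$\Box$
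\medskip

Our point set is $P=n^{-1/2}\,\mathbf e(\CC)$.

\section{Proofs of Theorems 1 and 3}

We define the {\em honest} words of level $j$ by recursion on $j$. They depend on previously chosen honest words $w_1,\dots,w_{j-1}$, and each of those comes with a set $Z_1,\dots,Z_{j-1}\subseteq\Omega$.

For $(a,b)\in L(D_1)\times L(D_2)$, let $Z(a,b)$ be the set of positions on whose stars both $a$ and $b$ vanish. Call $(a,b)$ {\em admissible} if $a\ne0$ and, with $Z_j=Z(a,b)$,
\begin{equation}\label{adm}
\Bigl|O_i\cap\bigcap_{j'\in J}Z_{j'}\Bigr|=t_{|J|}\qquad\text{whenever $i\in[m]$ and $\max J=j$.}
\end{equation}
For any pair $(a,b)$ put
\[
G_j=a^2-\omega b^2,\qquad s_{j,i}=\Lambda_i\bigl(1-G_j^{Q-1}\bigr).
\]
In $\Omega$, the zeros of $G_j$ are the common zeros of $a$ and $b$, and $s_{j,i}$ is their indicator on $O_i$.

Now let $(a,b)$ be admissible, so that $G_j\neq0$. We solve the equations belonging to $(j,i)$. Take $u=\Lambda_i(G_j^{Q-3})$, and interpolate the $f_\nu$ from Lemma~\ref{flow}, which applies by \eqref{adm}. Then all tests vanish on $O_i$, and Lemma~\ref{gadget}(b) supplies the remaining unknowns. In this way every unknown $y$ is written as $\hat y^+/\hat y^-$, where $\hat y^\pm\in L((c_1-6)D)$ and $\hat y^-$ has no zero on $O_i$. Fix one such solution for each admissible pair.

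For an assignment $\xi$ put
\[
H_i=\Lambda_i\Bigl(x\mapsto\sum_\nu v_{(x,\nu)}(\xi)\Bigr).
\]
As $p>\Delta$, this function is nonzero at $x\in O_i$ whenever some edge $(x,\nu)$ is violated. In particular, $H_i\ne0$ by Lemma~\ref{parity}(a). The honest word $w(a,b,\xi)$ has the components
\[
G_j,\qquad\Xi_{j,i}=G_j\,\Lambda_i(\iota\circ\xi),\qquad y^\pm=G_jH_i\,\hat y^\pm,\qquad V^{[i]}=Vs_{j,i},
\]
where $y$ runs over the unknowns belonging to $(j,i)$. All components lie in $L(c_1D)$ and vanish at every position where $G_j$ does. Hence \eqref{hard} holds. The set attached to this word is $Z_j=Z(a,b)$.

\begin{lemma}\label{complete}
Let $w_1,\dots,w_h$ be successively chosen honest words, and let $\epsilon_1,\dots,\epsilon_h\in\{-1,0,1\}$ be not all zero. Then $\psi(\sum_j\epsilon_jw_j)=n$.
\end{lemma}

\noindent{\bf Proof.} By Lemma~\ref{embed}, it suffices to show that no position is bad. Case (B1) is excluded because all components of $w_j$ vanish where $G_j$ does. The relations supported on levels with $\epsilon_j\ne0$ hold identically, and this excludes (B2). If the first two conditions of (B3) hold, then $\xi$ violates the edge $(x,\nu)$, and so $y^-(x)=\pm G_j(x)H_i(x)\hat y^-(x)\ne0$. \hfill$\Box$
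\medskip

The main step is the following.

\begin{lemma}\label{forcing}
For every choice of $w_1,\dots,w_{j-1}$, the set of honest words of level $j$ is $k$-forcing, where $k=\lfloor q/(3Q)\rfloor$.
\end{lemma}

\noindent{\bf Proof.} Let $F$ be a polynomial of degree at most $k$ that vanishes at all these words. We show in three steps that $F(0)=0$.

\smallskip
{\em Step 1: removing the certificate.} Let $w^\circ(a,b,\xi)\in\CC_j$ be defined like $w(a,b,\xi)$, but with all $y^\pm$ and their secondary components set to zero. This makes sense for {\em every} pair $(a,b)$, and is a polynomial map of degree at most $2Q$ in $(a,b)$. With $\mu$ from Lemma~\ref{parity}(b), put
\[
F^*(a,b)=\sum_\xi\mu(\xi)\,F\bigl(w^\circ(a,b,\xi)\bigr).
\]
Then $\deg F^*\le2Qk<q$ and $F^*(0,0)=F(0)$.

Fix an admissible pair. Each coordinate of $w^\circ$ is an affine function of the values $\iota(\xi(x))$. Each coordinate of $w-w^\circ$ is a linear combination of the $v_e(\xi)$, because the $\hat y^\pm$ do not depend on $\xi$. Hence $F(w)-F(w^\circ)$ is a sum of terms $v_e(\xi)F'(\xi)$, where $F'$ depends on at most $2k\le\lambda\gamma/(5\Delta)$ values of $\xi$. As $F(w)=0$ for every $\xi$, Lemma~\ref{parity}(b) shows that
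\begin{equation}\label{fstar}
F^*(a,b)=0\quad\text{for every admissible pair $(a,b)$.}
\end{equation}

{\em Step 2: cells and reserved stars.} The sets $Z_1,\dots,Z_{j-1}$ cut each orbit $O_i$ into $2^{j-1}$ {\em cells}. By inclusion and exclusion, \eqref{adm} is equivalent to a system of equations $|Z(a,b)\cap C|=t_C$, one for each cell $C$. Here $|C|$ is an alternating sum of terms $t_{|J|}$, and $t_C$ is the same sum with $t_{|J|+1}$ in place of $t_{|J|}$. By \eqref{targets}, for small $\kappa$ we have
\[
t_C\equiv|C|\pmod q,\qquad\tau^h\gamma/2\le t_C\le2\tau|C|.
\]

Let $E(a,b)$ be $1$ if $|Z(a,b)\cap C|\equiv t_C\pmod q$ for all cells, and $0$ otherwise. Then $E(0,0)=1$. The indicator of $x\in Z(a,b)$ is a polynomial of degree at most $2Q|\Sigma|$ in $(a,b)$. By Lucas' theorem, the indicator of $z\equiv t\pmod q$ equals $\binom{z-t-1}{q-1}$ modulo $p$. This is an integer combination of the $\binom zl$ with $l<q$, and if $z$ is a sum of indicators, then $\binom zl$ is their $l$-th elementary symmetric function. Therefore the product $F^*E$ has degree at most
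\[
k'=\bigl(1+2^{h+1}mQ|\Sigma|\bigr)q.
\]
For small $\kappa$ we have $k'<\gamma/50$, and $2|\Sigma|k'+q\le t_C$ for all $C$.

Choose $R\subset\Omega$ with $|R\cap C|=2t_C$ for every cell, such that no star meets the stars of two distinct points of $R$. This can be done greedily, treating the cells of each orbit in order of increasing size. Indeed, a chosen point excludes at most $|\Sigma|^4$ points, and at most $2^{h+2}\tau|C|$ points of the orbit are chosen up to the end of the treatment of $C$. For small $\tau$ we also have $|\Sigma R|\le\gamma/200$. Put
\[
\mathcal A=\{a\in L(D_1):a=0\text{ on }\Sigma R\},\qquad
\mathcal B=\{b\in L(D_2):b=0\text{ on }\Sigma R\setminus R\}.
\]
By Riemann--Roch, $\dim\mathcal A\ge\gamma/9-\gamma/12-\gamma/200>\gamma/50$.

\smallskip
{\em Step 3: interpolation.} Fix a nonzero $a\in\mathcal A$. Its zero set in $\Omega$ has the form $\Sigma R\cup Y$, with $Y$ disjoint from $\Sigma R$, and has at most $\gamma/9$ elements. Since $\deg D_2-\gamma/9>2g-2$, the values of $b$ on $R\cup Y$ are part of a system of linear coordinates on $\mathcal B$.

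Suppose that $b\in\mathcal B$ has at most $k'$ zeros on $Y$. We claim that $(F^*E)(a,b)=0$. Call a star {\em exceptional} if it contains one of these zeros. There are at most $|\Sigma|k'$ exceptional stars. Let $R'$ be the set of points of $R$ that lie in none of them. Then $|R\setminus R'|\le|\Sigma|k'$.

Form a cube in $\mathcal B$ through $b$, by letting the coordinate at each $x\in R'$ be either $0$ or a fixed nonzero value, and keeping all other coordinates. Let $b'$ run over this cube. Whether $a$ and $b'$ both vanish on a given exceptional star does not depend on $b'$. Any other star on which they both vanish is contained in $\Sigma R$. By the choice of $R$, it is the star of a point of $R$. Hence
\[
|Z(a,b')\cap C|=e_C+\bigl|\{x\in R'\cap C:b'(x)=0\}\bigr|,
\]
where $e_C$ is independent of $b'$ and $0\le e_C\le2|\Sigma|k'$.

By \eqref{fstar}, $F^*(a,b')=0$ if $b'$ has exactly $t_C-e_C$ zeros in $R'\cap C$ for every $C$. We have $q\le t_C-e_C\le|R'\cap C|-q$ and $\deg F^*<q$. Applying Lemma~\ref{slice} to one cell after another, we find that $F^*(a,b')=0$ whenever $E(a,b')=1$. This proves the claim.

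A nonzero polynomial function of degree at most $k'$ is nonzero at some point with at most $k'$ nonzero coordinates. (Reduce all exponents below $Q$, choose a monomial whose set of variables is minimal, and set the other variables to zero.) Apply this to the variables $b(x)-1$, $x\in Y$, with the other coordinates of $b$ fixed. The claim then shows that $(F^*E)(a,b)=0$ for {\em all} $b\in\mathcal B$.

In particular, $a\mapsto(F^*E)(a,0)$ vanishes on $\mathcal A\setminus\{0\}$. Its degree is less than $\dim\mathcal A$, so the sum of its values is zero. Hence it vanishes at $0$ as well, and $F(0)=(F^*E)(0,0)=0$. \hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem 1.} By Lemma~\ref{forcing}, there is a constant $\alpha_0>0$ such that the honest words of each level form an $\lfloor\alpha N\rfloor$-forcing subset of $\CC\setminus\{0\}$ for all $0<\alpha\le\alpha_0$. Apply Lemma~\ref{clp} with $k=\lfloor\alpha N\rfloor$. For large $\ell$, the density in its conclusion is at least $e^{-\beta N}$, where $\beta\to0$ as $\alpha\to0$. The density required in its hypothesis is exponentially small in $N$ for each fixed $\alpha$.

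Starting with $\beta_h=1$, we can therefore choose positive constants $\beta_{h-1},\dots,\beta_0$ with the following property for large $\ell$. If $A\subseteq\CC$ has density at least $e^{-\beta_{j-1}N}$, then for any honest $w_1,\dots,w_{j-1}$ there is an honest $w_j$ such that $A\cap(A-w_j)$ has density at least $e^{-\beta_jN}$.

Let $A_0\subseteq\CC$ have density at least $e^{-\beta_0N}$, and define $A_j=A_{j-1}\cap(A_{j-1}-w_j)$ in this way. For $v\in A_h$, the $2^h\ge r$ words
\[
v+\sum_{j\in J}w_j\qquad(J\subseteq[h])
\]
all belong to $A_0$. By Lemmas~\ref{embed} and~\ref{complete}, their images in $P$ are at mutual distance $1$, and $P$ has diameter $1$.

The set $P$ lies in a space of dimension $Bm\gamma$. Given a large $d$, Bertrand's postulate provides a prime $\ell$ with $d/9\le Bm\gamma\le d$. Then $N\ge d/(18Bm)$, and we may take $1+\eps=\exp(\beta_0/(18Bm))$. \hfill$\Box$

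\medskip
\noindent{\bf Proof of Theorem 3.} Use the construction with $h=1$, and write $\varphi=\varphi(\{1\})=n/(n-mt_1)$. For each position $x$, join two elements of $\FF^M$ if their difference is a bad block at $x$. Assign to each vertex of this graph a set of size $2B$, consisting of its incident edges and enough private elements. Two distinct vertices receive sets that share one element if they are adjacent, and none otherwise. Thus, for any $z$ and $z'$, the intersection has size $2B(1-\psi_x(z-z')/\varphi)$.

Use disjoint ground sets for different positions, and map each word to the union of the sets assigned to its blocks. The images are distinct subsets of size $2Bn$ of a ground set with at most $2B^2n$ elements. The images of $v$ and $w$ share $2B(n-\psi(v-w)/\varphi)$ elements. This number is at least $t=2Bmt_1$, with equality exactly when $\psi(v-w)=n$. By the preceding proof, a $(t+1)$-intersecting subfamily has density less than $e^{-\beta_0N}$. It remains to choose $\ell$ with $d/9\le2B^2n\le d$. \hfill$\Box$

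\section{Concluding remarks}

\noindent{\bf I. The dependence on $r$.} We first prove Proposition 4. By Jung's theorem, a set of diameter $1$ lies in a ball of radius $1/\sqrt2$. A regular simplex with $r$ vertices and unit sides has circumradius $\sqrt{(r-1)/(2r)}$. By Rogers' theorem~\cite{Ro63}, the ball can be covered by $(\frac r{r-1}+o(1))^{d/2}$ balls whose radii are smaller than this circumradius. Color each point by a small ball containing it. \hfill$\Box$
\smallskip

It was asked in~\cite{FPRR} whether $\chi_{r+1}(d)=o(\chi_r(d))$ for every $r$. We do not settle this. However, Theorem 1 and Proposition 4 show that for every $r$ there is an $r'>r$ such that $\chi_{r'}(d)/\chi_r(d)$ tends to zero exponentially fast.

\begin{quest}
How fast does the best value of $\eps(r)$ in Theorem 1 tend to zero? Is it at least a negative power of $r$?
\end{quest}

\medskip
\noindent{\bf II. The base of the exponential.} Our argument spends a huge constant number of dimensions on each position. It therefore improves on~\cite{AKKR} only for very large $d$, and says nothing about the sharpness of Schramm's constant $\sqrt{3/2}$.

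\begin{quest}
Does $\lim_{d\to\infty}b(d)^{1/d}$ exist, and is it smaller than $\sqrt{3/2}$?
\end{quest}

\end{document}
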